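\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\bV{\mathbb{V}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\sH{\mathsf{H}}
\def\sI{\mathsf{I}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fu{\mathfrak{u}}
\def\ee{\varepsilon}
\def\rD{{\rm D}}
\def\re{{\rm e}}
\def\vol{{\rm vol}}
\def\Ad{{\rm Ad}}
\newcommand{\myStep}[2]{\medskip\noindent{\bf Step #1} --- #2\\}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{A positive Lyapunov exponent yields an SRB measure for almost every two-piece piecewise-linear map on $\R^N$.}
\author{Claude}
\date{Autonomous unpublished manuscript}
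\maketitle

\begin{abstract}
We prove that for every $N$, and for Lebesgue almost every continuous map on $\R^N$ with two affine pieces, a positive Lyapunov exponent on a positive-volume set of bounded orbits implies the existence of a Sinai--Ruelle--Bowen (SRB) measure. The same holds for almost every instance of the $N$-dimensional border-collision normal form. Nothing is assumed about the remaining exponents, and the map need not be invertible or dissipative, or have a dominated splitting. When the exponent comes from an invariant expanding cone, every limiting distribution of almost every orbit is an SRB measure. The ergodic SRB measures satisfy Pesin's entropy formula and are physical whenever they have no zero exponent. The main step is a rigidity theorem: an invariant measure that is absolutely continuous along one expanding direction is absolutely continuous along all of them.
\end{abstract}

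\section{Introduction}
\label{sec:intro}

Continuous maps with two affine pieces describe the dynamics near border-collision bifurcations, and so arise in models of impacts, friction and switching \cite{DiBu08,Si16}. They can be chaotic throughout open regions of parameter space \cite{BaYo98}. A practical way to prove this is to construct an invariant expanding cone \cite{GlSi19,GhSi24}. Simpson \cite{Si20} showed that it is enough for the cone to be invariant and expanding for the matrix products given by a generating set of words. His criterion is valid in any number of dimensions, and he identified higher-dimensional families as the next target.

The output of the cone method is one positive Lyapunov exponent. For a statistical description of the chaos one wants an SRB measure, that is, an invariant measure that is absolutely continuous along unstable manifolds \cite{Yo02}. For piecewise-linear maps these have been constructed when every direction is expanded \cite{Bu99,Ts01,Gl15}, and when uniform expansion is complemented by uniform contraction \cite{CoLe84,Yo85,Gl17}. Such hypotheses constrain all $N$ directions and are far harder to verify than the existence of one cone.

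Whether exponents alone suffice is the subject of Viana's conjecture \cite{Vi98}. For $C^\infty$ surface diffeomorphisms one positive exponent is enough \cite{Bu24,BuCr22}. In higher dimensions it is not. Ben Ovadia and Burguet \cite{BeBu25} show that one obtains a measure that is absolutely continuous along \emph{some} expanding discs, but point out that the product of Bowen's eye with an Anosov map has no SRB measure; see also \cite{No26}. They obtain SRB measures under additional hypotheses on the other exponents. Brown, Eskin, Filip and Rodriguez Hertz \cite{BrEs25} show how measures of this type gain further invariance, provided a quantitative non-integrability condition holds.

Here we show that for almost every two-piece piecewise-linear map, in every dimension, one positive exponent is enough. These maps have finitely many parameters, so local perturbations are unavailable, and the measures to be controlled depend on the parameters in an unknown way. We therefore prove a statement about all invariant measures at once: if an ergodic measure is absolutely continuous along an expanding line field, then it is an SRB measure.

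The proof has two halves. First we enlarge the line field to a maximal family of unipotent group orbits along which the measure is absolutely continuous, and show that maximality makes long blocks of the symbolic itinerary nearly independent. The search for extra invariance of leafwise measures follows \cite{BeQu11,EsMi18,BrEs25} and uses a form of Ratner's shearing \cite{Ra91}, but we replace the drift arguments of those works by an entropy estimate. Second we multiply both matrices of the map by a scalar $t$. If the group orbits missed an unstable direction, near independence would make this degeneracy persist to high order in $t$, and this is ruled out by an expansion at $t=\infty$. The use of entropy at exponentially small scales, and of a finite order of vanishing in a parameter, is inspired by Hochman \cite{Ho14}.

In \S\ref{sec:bcnf} we state the result for the border-collision normal form, and in \S\ref{sec:main} we give definitions and the general theorems. Section \ref{sec:typical} treats the conditions on the parameters and \S\ref{sec:segments} constructs the line field. The first half of the rigidity argument occupies \S\ref{sec:group} and \S\ref{sec:indep}, and the second half occupies \S\ref{sec:scale}. The theorems are proved in \S\ref{sec:proofs}, and \S\ref{sec:conc} lists what remains open.

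\section{SRB measures in the $N$-dimensional border-collision normal form}
\label{sec:bcnf}

We study maps
\begin{equation}
f(x)=\begin{cases} A_Lx+b, & x_1\le 0,\\ A_Rx+b, & x_1\ge 0,\end{cases}
\qquad A_R-A_L=\zeta e_1^{\sf T},
\label{eq:f}
\end{equation}
on $\R^N$. The \emph{border-collision normal form} (BCNF) \cite{NuYo92,Di03} is the case that $b=\pm e_1$ and $A_L$, $A_R$ are companion matrices: they have arbitrary first columns, ones on the superdiagonal, and zeros elsewhere. Its parameter $\theta\in\R^{2N}$ consists of the two first columns.

If $A_L$ and $A_R$ are invertible, then the forward orbit of almost every $x$ misses the switching manifold $\Sigma=\{x_1=0\}$, and we set
\[
\lambda(x)=\limsup_{n\to\infty}\frac1n\ln\|\rD f^n(x)\|.
\]
A \emph{limiting distribution} of $x$ is a weak limit point of $\frac1n\sum_{j<n}\delta_{f^j(x)}$. A measure is \emph{physical} if these averages converge to it for a positive-volume set of points, its \emph{basin}. We say $v\ne0$ is \emph{uniformly expanded} at $x$ if there are $c,\chi_0>0$ with
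\begin{equation}
\|\rD f^{n+m}(x)v\|\ge c\,\re^{\chi_0m}\|\rD f^n(x)v\|,\qquad\text{for all } m,n\ge0.
\label{eq:unif}
\end{equation}
In the setting of \cite{Si20}, this holds for every nonzero $v$ in the cone and every $x$ whose itinerary is generated by the word set.

\begin{theorem}
Let $N\ge1$ and $b=\pm e_1$. For Lebesgue almost every $\theta\in\R^{2N}$ the BCNF has the following properties.
\begin{enumerate}
\item[(a)] For almost every $x$ with a bounded forward orbit and $\lambda(x)>0$, some limiting distribution of $x$ gives positive weight to ergodic SRB measures whose largest exponent is at least $\lambda(x)$. In particular, if such points have positive volume then there is an ergodic SRB measure.
\item[(b)] Fix $v\ne0$. For almost every $x$ with a bounded forward orbit at which $v$ is uniformly expanded, almost every ergodic component of every limiting distribution of $x$ is an SRB measure.
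\item[(c)] The entropy of every ergodic SRB measure is the sum of its positive exponents. If it has no zero exponent then it is physical.
\end{enumerate}
\label{th:bcnf}
\end{theorem}

The obstacle is visible in the instance $f(x)=(x_2+1,-2|x_1|)$. In the coordinates $(x_1,x_2+1)$ its second iterate is the product of two copies of the tent map $y\mapsto1-2|y|$. Take Lebesgue measure in one factor and the fixed point $\frac13$ in the other, and average under $f$. The result is ergodic and absolutely continuous along expanding segments. It has two positive exponents, so it is not an SRB measure. We must show that for almost every $\theta$ no such measure exists, however irregular it may be in the transverse directions.

\section{Main definitions and a rigidity theorem}
\label{sec:main}

\subsection{Typical maps}

Let $G\subset{\rm GL}_{N+1}(\R)$ be the affine group of $\R^N$. For $s\in\{L,R\}$ let $\Pi_s$ be the corresponding closed half-space, and let
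\[
g_s(t)=\begin{bmatrix}tA_s&b\\0&1\end{bmatrix},\qquad g_s=g_s(1).
\]
For a word $w=w_0\cdots w_{n-1}$ write $g_w=g_{w_{n-1}}\cdots g_{w_0}$, and define $g_w(t)$ and $A_w$ likewise. The prefix of $w$ of length $j$ is $w|j$. Let $\Xi_n=\{i2^j \mid i,j\in\mathbb{Z},\ |i|\le2^n,\ |j|\le n^2\}$.

\begin{definition}
The map \eqref{eq:f} is \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] The entries of $(A_L,\zeta,b)$ are algebraically independent over $\mathbb{Q}$.
\item[(T2)] For every set $S\subset G^p\times\R^q$ that is semialgebraic over $\mathbb{Q}$ there is $\sigma_0\ge1$ with this property. For all large $n$, all words $w^1,\ldots,w^p$ of length at most $n$, and all $c\in\Xi_n^q$, the statement $(g_{w^1}(t),\ldots,g_{w^p}(t),c)\in S$ has the same truth value for all real $t$ with $|t-1|\le\re^{-\sigma_0n}$.
\end{enumerate}
\end{definition}

\subsection{SRB measures and segment measures}

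All invariant measures below are compactly supported probability measures. We identify such a measure $\nu$ with its natural extension, a shift-invariant measure on orbits $(x_n)_{n\in\mathbb{Z}}$, and write $x=x_0$. From here on subscripts on $x$ denote time. For typical maps $\nu(\Sigma)=0$ (Lemma \ref{le:hits}), so $x_n\in\Pi_{s_n}$ defines symbols $s_n$. If $\nu$ is ergodic, Oseledets' theorem for the cocycle $A_{s_0}$ gives exponents $\lambda_1\ge\cdots\ge\lambda_N$. Let $E^u$, $E^s$ and $E^{cs}$ be the sums of the Oseledets spaces with positive, negative and non-positive exponents.

\begin{definition}
An ergodic measure is an \emph{SRB measure} if $E^u\ne\{0\}$ and the conditional law of $x$, given $(s_n)_{n<0}$ and the plane $x+E^u$, is absolutely continuous on that plane.
\label{df:srb}
\end{definition}

By Lemma \ref{le:slow}, a neighbourhood of $x$ in $x+E^u$ is then a local unstable manifold, so this is the usual notion.

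\begin{definition}
An ergodic measure is a \emph{segment measure} if it has an ergodic lift to sequences $(x_n,v_n)$, where the $v_n$ are directions with $v_{n+1}=A_{s_n}v_n$, such that the exponent $\chi$ along $v_0$ is positive and the conditional law of $x$, given $(s_n)_{n<0}$ and the line $\ell=x+\R v_0$, is absolutely continuous on $\ell$.
\label{df:seg}
\end{definition}

\subsection{Statements}

\begin{theorem}
Every segment measure of a typical map is an SRB measure.
\label{th:rigid}
\end{theorem}

\begin{theorem}
Every typical map has properties (a)--(c) of Theorem \ref{th:bcnf}. The map \eqref{eq:f} is typical for Lebesgue almost every $(A_L,\zeta,b)$.
\label{th:main}
\end{theorem}

\section{Properties of typical maps}
\label{sec:typical}

\begin{lemma}
If $(A_L,\zeta,b)$ satisfies {\rm (T1)}, then $(t_0A_L,t_0\zeta,b)$ is typical for all $t_0>0$ outside a set of Hausdorff dimension zero. Almost every map \eqref{eq:f} is typical.
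\label{le:ae}
\end{lemma}

\begin{proof}
Condition (T1) fails for only countably many $t_0$. A given $S$ is described by the signs of finitely many polynomials. Substituting the words and constants allowed at level $n$ gives $\re^{O(n)}$ polynomials in $t$ of degree $O(n)$. Those that are not identically zero have at most $\re^{Cn}$ roots in total. If (T2) fails for $S$ at $t_0$, then for every $\sigma_0$ the number $t_0$ lies within $t_0\re^{-\sigma_0n}$ of one of these roots for infinitely many $n$. Such numbers form a set of dimension at most $C/\sigma_0$ for every $\sigma_0$. There are countably many $S$, so the first claim follows. Typicality is a Borel condition, so the second follows by Fubini's theorem.
\end{proof}

From now on $f$ is typical. We use the fact that $\det[\mu_j^{n_i}]\ne0$ for distinct positive $\mu_j$ and distinct integers $n_i$.

\begin{lemma}
No orbit meets $\Sigma$ more than $N$ times. Hence $\Sigma$ is null for all invariant measures. Also, for each cube $B$ and $m\ge1$ there is $\delta_m>0$ such that the points of any subset of $B$ of diameter at most $\delta_m$ have at most $2^N$ itineraries of length $m$.
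\label{le:hits}
\end{lemma}

\begin{proof}
Suppose the orbit of $x$ follows $w$ and meets $\Sigma$ at times $n_0<\cdots<n_N$. The first rows of the matrices $g_{w|n_i}$ annihilate $(x,1)$, so their determinant vanishes. This determinant is an integer polynomial in the parameters. Take $\zeta=0$, $b=e_1$, and a companion matrix $A_L$ with distinct positive eigenvalues other than $1$. Every eigenvector of $g_L$ then has a nonzero first entry, so the determinant is a nonzero multiple of $\det[\mu_j^{n_i}]$, where the $\mu_j$ are the eigenvalues of $g_L$. Thus the polynomial is nonzero, contradicting (T1). The other claims follow from recurrence and compactness.
\end{proof}

For an infinite word $w$ define the formal series $\beta_w(t)=\sum_{j\ge1}t^{-j}A_{w|j}^{-1}b$.

\begin{lemma}
Suppose $w^1,\ldots,w^N$ first disagree with $w$ at $N$ distinct indices. Then the series $\beta_{w^i}-\beta_w$ are linearly independent over the field $\R((t^{-1}))$. The same is true if $A_L$ and $A_R$ are replaced by their inverses.
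\label{le:formal}
\end{lemma}

\begin{proof}
We have $(A_L^{-1}-A_R^{-1})b=(e_1^{\sf T}A_R^{-1}b)A_L^{-1}\zeta=(e_1^{\sf T}A_L^{-1}b)A_R^{-1}\zeta$. So if the first disagreement is at index $n$, the leading coefficient of $\beta_{w^i}-\beta_w$ is a nonzero multiple of $A_{w|(n+1)}^{-1}\zeta$. For the inverse matrices it is a nonzero multiple of $A_{w_0}\cdots A_{w_{n-1}}\zeta$. In either case the determinant of these $N$ vectors is a rational function of the parameters over $\mathbb{Q}$. It is nonzero when $A_L$ is diagonal with distinct positive entries and $\zeta=\ee(1,\ldots,1)$ with $\ee>0$ small. By (T1) the leading coefficients are independent, and so are the series.
\end{proof}

\section{From a positive exponent to segment measures}
\label{sec:segments}

Here we push forward length on a segment, in the manner of \cite{PeSi82,Yo85,BeBu25}.

\begin{proposition}
Fix $v\ne0$. For almost every $x$ with a bounded forward orbit the following holds. Let $v_n$ be the direction of $\rD f^n(x)v$, and let $\mu$ be any limiting distribution of the sequence $(x_n,s_n,v_n)$, regarded as a shift-invariant measure on two-sided sequences. Let $\chi$ be the exponent along $v_0$. Then $\mu$ is the sum of shift-invariant measures $\mu_0$ and $\mu_1$, where $\int\chi\,d\mu_0\le0$ and almost every ergodic component of $\mu_1$ with $\chi>0$ is a lift as in Definition \ref{df:seg}.
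\label{pr:seg}
\end{proposition}

\begin{proof}
\myStep{1}{A random sequence of segments.}
Fix a cube $B$, let $I_0$ be its intersection with a line parallel to $v$, and choose $x$ uniformly in $I_0$. By Fubini's theorem we may assume that the orbit almost surely misses $\Sigma$, and it suffices to treat almost every $x$ whose orbit stays in $B$. While the orbit stays in $B$ put
\[
I_{n+1}=B\cap g_{s_n}(I_n\cap\Pi_{s_n}),\qquad
\iota_n=\ln\frac{|g_{s_n}I_n|}{|I_{n+1}|},\qquad
\phi_n=\ln\frac{\|A_{s_n}v_n\|}{\|v_n\|}.
\]
Let $\cA_n$ record the symbols before time $n$ and any exit from $B$ up to time $n$. Given $\cA_n$ and no exit, $x_n$ is uniform on $I_n$, and $\re^{-\iota_n}$ is the conditional probability of the next observed step. Thus $\iota_n$ has uniformly bounded conditional moments of each order. Variables that are undefined because of an exit are set to zero.

If $Y_n$ is $\cA_{n+m}$-measurable with $m$ fixed and $\sup_n\bE Y_n^2<\infty$, then the martingale law of large numbers gives
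\begin{equation}
\frac1n\sum_{j<n}\big(Y_j-\bE(Y_j\mid\cA_j)\big)\to0\quad\text{almost surely}.
\label{eq:lln}
\end{equation}
We use this for countably many sequences. With $Y_n=\iota_n^2$ it shows that $\iota_n$ is uniformly integrable along the orbit. Lift $\mu$ to a limiting distribution $\bP$ of $(x_n,s_n,v_n,I_n,\iota_n)$, where segments may degenerate to points. Since $|I_1|\le\|A_{s_0}\||I_0|$, the event $Z=\{|I_0|=0\}$ is invariant up to a null set. Let $\mu_0$ and $\mu_1$ be the projections of the restrictions of $\bP$ to $Z$ and its complement.

\myStep{2}{Degenerate segments.}
The increments of $\ln|I_n|$ are $\phi_n-\iota_n$. The sequence $\min(\ln|I_n|,-R)$ is bounded above, so its increments have non-positive limiting average. These increments are continuous functions of $(|I_n|,\phi_n-\iota_n)$, are dominated by $|\phi_n-\iota_n|$, and extend continuously to $|I_n|=0$ with the value $\phi_n-\iota_n$. Passing to $\bP$ and letting $R\to\infty$ gives $\int_Z(\phi_0-\iota_0)\,d\bP\le0$.

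Take a continuous $\psi$ with $0\le\psi\le1$ and $\psi(0)=1$ that vanishes beyond $\delta_m$. By Lemma \ref{le:hits}, the conditional expectation of $\psi(|I_n|)(\iota_n+\cdots+\iota_{n+m-1})$ is bounded by a sum of at most $2^N$ terms $-p\ln p\le1$. By \eqref{eq:lln}, $m\int_Z\iota_0\,d\bP\le2^N$. As $m$ is arbitrary, $\int\chi\,d\mu_0=\int_Z\phi_0\,d\bP\le0$.

\myStep{3}{Absolute continuity.}
Let $\cA$ be generated by $(s_j)_{j<0}$ and $(v_j,I_j)_{j\le0}$. Let $\Psi$ be a continuous function of finitely many of these variables, with value $\Psi_n$ at time $n$, and let $\varphi$ be continuous on $B$. Apply \eqref{eq:lln} to $Y_n=\Psi_n\bE(\varphi(x_n)\mid\cA_{n+m})$, for countable dense sets of $\Psi$ and $\varphi$. Writing $\langle\varphi\rangle_I$ for the average over $I$, which is continuous in $I$, we obtain
\[
\int\Psi\,\langle\varphi\rangle_{g_{s_0\cdots s_{m-1}}^{-1}I_m}\,d\bP=\int\Psi\,\langle\varphi\rangle_{I_0}\,d\bP.
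\]
This extends to bounded $\cA$-measurable $\Psi$. The event $\{\chi>0\}$ belongs to $\cA$, and on it the segments on the left shrink to $x$ as $m\to\infty$. So on this event $x$ is uniform on $I_0$ given $\cA$. Also the backward images of $I_0$ shrink, so backward Birkhoff averages of continuous functions of $(x_n,s_n,v_n)$ are $\cA$-measurable there. These averages identify the ergodic component of $\mu$. Hence on $\{\chi>0\}\setminus Z$ the law of $x$, given the component, the past symbols and $\ell$, is a mixture of uniform laws on nondegenerate segments of $\ell$.
\end{proof}

\section{Conditional measures and a maximal group}
\label{sec:group}

Let $(\Omega,\bP,T)$ be an ergodic invertible extension of an ergodic measure with $E^u\ne\{0\}$. Fix a cube $B$ whose interior contains the support. Let $g^{(n)}$, for $n\in\mathbb{Z}$, be the cocycle generated by $g_{s_0}$. An object $Y(\omega)$ is \emph{equivariant} if $Y(T\omega)=g_{s_0}Y(\omega)$. We write $\sH$ for Shannon entropy and $\sI$ for mutual information.

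\begin{definition}
A $\sigma$-algebra $\cG$ is a \emph{past} if $(s_n)_{n<0}$ and $x+E^u$ are $\cG$-measurable and $T^{-1}\cG=\cG\vee\sigma(s_0)$. We put $\cG_n=T^{-n}\cG$, $\cG_\infty=\bigvee_n\cG_n$, and $h_\cG=\sH(s_0\mid\cG)$.
\end{definition}

Two points of $x+E^u$ cannot both remain bounded under $g^{(n)}$ as $n\to\infty$. Hence $x$ is $\cG_\infty$-measurable, as is the Oseledets splitting.

\subsection{Three lemmas on conditional laws}

In this subsection $\cG$ is any past, and laws are conditional on $\cG$.

\begin{lemma}
Let $\varphi$ be an equivariant $\cG_\infty$-measurable map into an affine or projective space on which $G$ acts algebraically. The Zariski closure $Z$ of the support of its law is irreducible and equivariant, and every proper algebraic subset of $Z$ has probability zero.
\label{le:zar}
\end{lemma}

\begin{proof}
Let $j(\omega)$ be the least dimension of an algebraic set of positive probability. Conditioning on $s_0$ shows $j\circ T\ge j$, so $j$ is constant. Let $p(\omega)$ be the largest probability of an irreducible set $Z$ of dimension $j$. On $\{\varphi\in Z\}$, martingale convergence gives $p\circ T^n\ge\bP(\varphi\in Z\mid\cG_n)\to1$. By ergodicity $p=1$ almost surely. All claims follow, equivariance by the uniqueness of $Z$.
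\end{proof}

In particular the affine span $E\subset x+E^u$ of the law of $x$ is equivariant, and hyperplanes of $E$ have probability zero.

\begin{lemma}
Almost surely, for all $x'$ in some neighbourhood of $x$ in $E$ and all $j\ge0$, the point $g^{(-j)}x'$ lies in $B$ and on the same side of $\Sigma$ as $x_{-j}$.
\label{le:slow}
\end{lemma}

\begin{proof}
Let $E'$ be the unit ball about $x$ in $E$. Its backward images shrink and no $x_{-j}$ lies on $\Sigma$, so it suffices to show that $g^{(-j)}E'$ meets $\Sigma$ for only finitely many $j$.

Choose $\delta>0$ so that the event $O\in\cG$, on which the $\delta$-neighbourhood of every hyperplane of $E$ has probability at most $\frac12$, has $\bP(O)>0.9$. The set $F=(g^{(m)})^{-1}(B\cap E\circ T^m)$ contains $x$ and is $\cG_m$-measurable. Choose $m$ so that $O'=\{{\rm diam}\,F\le\delta/2\}$ has $\bP(O')>0.9$.

Fix $j$. If $\Sigma$ meets $E\circ T^{-j}$, it does so in a hyperplane, whose image at time $i\ge-j$ we call $S_i$. Let $O_i$ be the event that $S_i$ exists, $T^i\omega\in O$, and $F(T^i\omega)$ lies within $\delta$ of $S_i$. Then $O_i\in\cG_{i+m}$ and $\bP(O_i\mid\cG_i)\le\frac12$. By Azuma's inequality in each residue class modulo $m$, the probability that more than $\frac34j$ of the events $O_{-j},\ldots,O_{-1}$ occur is exponentially small in $j$. Almost surely this happens for only finitely many $j$.

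If $g^{(-j)}E'$ meets $\Sigma$, then ${\rm dist}(x_i,S_i)\le\delta/2$ for $-j\le i\le-i_0$, where $i_0(\omega)$ does not depend on $j$. For these $i$, the event $O_i$ occurs whenever $T^i\omega\in O\cap O'$. By Birkhoff's theorem this gives more than $\frac34j$ occurrences if $j$ is large.
\end{proof}

Let $K(\omega)$ be the compact convex set of all $x'\in B$ with $g^{(-j)}x'\in B\cap\Pi_{s_{-j}}$ for every $j\ge1$.

\begin{lemma}
Let $D\subset x+E^u$ be a $\cG$-measurable equivariant connected algebraic submanifold. Let $\vol_D$ be a $\cG$-measurable volume on $D$ that $g_{s_0}$ carries to a constant multiple of $\vol_{D\circ T}$. If the law of $x$ is absolutely continuous on $D$, then it is the normalised restriction of $\vol_D$ to $K$.
\label{le:unif}
\end{lemma}

\begin{proof}
Partition $D\cap K$, up to a null set, by the first $n$ symbols and the time of any exit from $B$ up to time $n$. The cell of $x$ is $(g^{(n)})^{-1}((D\cap K)\circ T^n)$, and it shrinks to $\{x\}$. By martingale convergence, the cell averages of the density of $x$ converge to that density in $L^1$. So if $\epsilon$ is the total variation distance between the two measures in the statement, then $\bE(\epsilon\circ T^n)\to0$. By stationarity $\epsilon=0$.
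\end{proof}

\subsection{Admissible groups}

Let $\Lambda_0={\rm diag}(\lambda_1,\ldots,\lambda_N,0)$, an element of the Lie algebra $\fg$ of $G$. The eigenvalues of ${\rm ad}\,\Lambda_0$ are called \emph{weights}. Split $\fg=\fu\oplus\mathfrak{p}$ according to positive and non-positive weights. Let $M\subset G$ consist of the linear maps that commute with $\Lambda_0$, let $U=\exp\fu$, and let $P$ be generated by $M$ and $\exp\mathfrak{p}$. The group $U$ is unipotent, and we use the standard properties of such groups \cite{CoGr90}. Their connected subgroups are algebraic and unimodular, and have closed orbits and connected normalisers. If $H\subset U$ is connected and its Lie algebra $\fh$ is ${\rm ad}\,\Lambda_0$-invariant, then $h\mapsto\Ad(h)\Lambda_0$ is a polynomial isomorphism from $H$ to $\Lambda_0+\fh$.

A \emph{frame} at $\omega$ is an element $z\in G$ with $z\cdot0=x$ whose linear part carries the eigenspaces of ${\rm diag}(\lambda_1,\ldots,\lambda_N)$ to the corresponding Oseledets spaces. It is unique up to right multiplication by $M$. Put
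\[
\Lambda(\omega)=z\Lambda_0z^{-1},\qquad U(\omega)=zUz^{-1}.
\]
The past symbols determine the filtration by backward growth rates. So $U(\omega)$ is measurable with respect to every past, and on each atom the values of $\Lambda$ differ by elements of its Lie algebra $\fu(\omega)$.

In any rational representation of $G$, the Oseledets spaces of $g^{(n)}$ are the eigenspaces of $\Lambda$. An equivariant subspace is the sum of its intersections with the Oseledets spaces, so it is $\Lambda$-invariant. Applying this to spaces of polynomials shows that
\begin{equation}
\text{every equivariant algebraic set is invariant under }\exp(\R\Lambda).
\label{eq:graded}
\end{equation}

\begin{definition}
Let $H(\omega)\subset U(\omega)$ be a measurable equivariant family of connected subgroups. Let $\cF$ be the past generated by $(s_n)_{n<0}$, the group $H(\omega)$, and its orbit through $(x,\Lambda)\in\R^N\times\fg$. The family is \emph{admissible} if $D=H(\omega)x$ has positive dimension and, given $\cF$,
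\begin{enumerate}
\item[(A1)] the law of $x$ is absolutely continuous on $D$, and
\item[(A2)] the law of $\Lambda$ gives zero mass to proper algebraic subsets of $\Ad(H(\omega))\Lambda$.
\end{enumerate}
\end{definition}

\begin{lemma}
The lift of a segment measure carries an admissible family.
\end{lemma}

\begin{proof}
Let $\cG$ be generated by $(s_n)_{n<0}$ and $\ell$, and let $Z$ be given by Lemma \ref{le:zar} for $\varphi=\Lambda$. The Lie algebra $\mathfrak{s}$ of the stabiliser of the pair $(\ell,Z)$ is $\cG$-measurable. By \eqref{eq:graded} it contains $\Lambda$ almost surely, so it contains $Z$. Put $\fh(\omega)=\mathfrak{s}\cap\fu(\omega)$ and $H(\omega)=\exp\fh(\omega)$. Then
\[
Z\subset\Lambda+\fh(\omega)=\Ad(H(\omega))\Lambda\subset Z.
\]
As an affine vector field, $\Ad(h)\Lambda$ has exactly one zero on $\ell$, namely $hx$, because $\chi\ne0$. Thus the orbit of $(x,\Lambda)$ is determined by $(\ell,Z)$, and $H(\omega)x$ carries the law of $x$. Since unipotent maps of a line are translations, $H(\omega)x=\ell$. Hence $\cF=\cG$, and (A1) and (A2) hold.
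\end{proof}

For the rest of this section and in \S\ref{sec:indep} we fix an admissible family of maximal dimension. The $M$-conjugacy class of $z^{-1}H(\omega)z$ is $T$-invariant. Orbits of real algebraic actions are locally closed, so the class is almost surely constant \cite{Zi84}. We choose frames for which $z^{-1}H(\omega)z$ is a fixed group $H$. These are unique up to the normaliser $M_H$ of $H$ in $M$, which contains $\exp(\R\Lambda_0)$. We make $z$ unique by requiring $zU$ to lie in the image of a fixed Borel section of $G/U\to G/UM_H$.

With $y=zH$, the past $\cF$ is generated by $(s_n)_{n<0}$ and $y$. By (A2), the law of $z$ given $\cF$ gives zero mass to proper algebraic subsets of $y$. Define the cocycle $a^{(n)}\in M_H$ by
\begin{equation}
g^{(n)}z=(z\circ T^n)\,a^{(n)}.
\label{eq:a}
\end{equation}
It is a Borel function of $zU$ and the symbols between times $0$ and $n$. The matrix $\re^{n\Lambda_0}$ is central in $M$, and Oseledets' theorem gives
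\begin{equation}
\big\|(\re^{-n\Lambda_0}a^{(n)})^{\pm1}\big\|\le\re^{o(|n|)}\quad\text{in probability}.
\label{eq:sub}
\end{equation}
Let $\vol_y$ be the image under $z$ of a fixed $H$-invariant volume on $H\cdot0$. Lemma \ref{le:unif} applies to $\cF$ and $\vol_y$.

\subsection{A consequence of maximality}

Let $\hat H$ be the normaliser of $H$ in $U$, let $Q=\hat H/H$, and let $\hat\cF\subset\cF$ be the past generated by $(s_n)_{n<0}$ and $z\hat H$. Consider the space of Radon measures on $Q$ whose support contains the identity, taken up to scalar multiples. It is separable and metrisable, and $M_H$ acts on it continuously by conjugation.

\begin{proposition}
There is an $\cF$-measurable map $\rho$ into this space such that $\rho\circ T=a^{(1)}\cdot\rho$ and $\cF=\hat\cF\vee\sigma(\rho)$.
\label{pr:rho}
\end{proposition}

\begin{proof}
\myStep{1}{Construction.}
Let $Y(\omega)=z\hat H/H$ and $O(\omega)=\{y'\in Y(\omega)\mid\vol_{y'}(K(\omega))>0\}$. Let $m_\omega$ be the law of $y$ given $\hat\cF$, multiplied by the function $y'\mapsto1/\vol_{y'}(K)$. Identify $Y(\omega)$ with $Y(T\omega)$ by $y'\mapsto y''=g_{s_0}y'(a^{(1)})^{-1}$, so that $O(T\omega)\subset O(\omega)$. By Lemma \ref{le:unif}, the conditional probability of the symbol $s_0$ at $y'$ is proportional to $\vol_{y''}(K(T\omega))/\vol_{y'}(K(\omega))$. By Bayes' rule, $m_{T\omega}$ is proportional to the restriction of $m_\omega$ to $O(T\omega)$.

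Carry $m_{T^{-n}\omega}$ to $Y(\omega)$ and scale it to agree with $m_\omega$ on $O(\omega)$. These measures increase with $n$ to a limit $\hat m_\omega$, which is $\hat\cF$-measurable and equivariant up to scalars. Let $\rho(\omega)$ be its pull-back under the bijection $Q\to Y(\omega)$, $c\mapsto yc$. Then $\rho\circ T=a^{(1)}\cdot\rho$, and almost surely the support of $\rho$ contains the identity.

Let $E$ be the affine span of the law of $x$ given $\hat\cF$. By (A1) and the equivariance of $E$, the measure $\hat m_\omega$ is carried by those $y'$ with $y'\cdot0\subset E$. By Lemma \ref{le:slow}, $K$ contains a neighbourhood of $x$ in $E$. So $\vol_{y'}(K)$ is bounded below for such $y'$ near $y$, and $\rho$ is finite near the identity. By \eqref{eq:sub}, conjugation by $a^{(-n)}$ contracts compact subsets of $Q$ to the identity. Equivariance now shows that $\rho$ is a Radon measure.

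\myStep{2}{The stabiliser is trivial.}
Let $S(\omega)\subset Q$ be the closed group of left translations that preserve $\rho$ up to a scalar. It is equivariant under conjugation by $a^{(1)}$. If it were disconnected, the distance from the identity to its other components would tend to zero in probability along backward orbits, which is impossible for a positive stationary sequence. So $S(\omega)$ is connected. The logarithm of the scalar is a homomorphism $S(\omega)\to\R$. The norm of its derivative tends to zero in probability along forward orbits, so it is zero. Thus $S(\omega)$ preserves $\rho$ exactly.

Let $H'(\omega)$ be the group of elements of $z\hat Hz^{-1}$ that preserve $\hat m_\omega$. It is connected, equivariant and $\hat\cF$-measurable, and $H'(\omega)/H(\omega)\cong S(\omega)$. The law of $y$ given $\hat\cF$ is absolutely continuous with respect to $\hat m_\omega$. So, given $\hat\cF$ and the orbit $H'(\omega)y$, the law of $y$ is absolutely continuous with respect to Haar measure on that orbit. By Fubini's theorem, (A1) and (A2) for $H$ imply (A1) and (A2) for $H'$ under this conditioning. They persist under the coarser conditioning in the definition of admissibility. By maximality $H'(\omega)=H(\omega)$, so $S(\omega)$ is trivial.

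Finally, if $\omega$ and $\omega'$ lie in one atom of $\hat\cF$ and $y(\omega')=y(\omega)c$, then $\rho(\omega')$ is the left translate of $\rho(\omega)$ by $c^{-1}$. Hence $\rho$ determines $y$ on each atom.
\end{proof}

\section{Near independence of long blocks}
\label{sec:indep}

We say a past $\cG$ is \emph{block independent} if, for every integer $C\ge1$,
\begin{equation}
\sI(s_0\cdots s_{n-1}\,;\,s_n\cdots s_{n+Cn-1}\mid\cG)=o(n).
\label{eq:indep}
\end{equation}
A \emph{branch at time $n$} is a sample from the atom of $\cG_n$ that contains $\omega$. Different branches are taken conditionally independent of each other and of $\omega$, given $\cG_n$. By this independence, the information that $k$ branches carry about $s_0\cdots s_{n-1}$ is at most $k$ times that carried by one. So \eqref{eq:indep} extends to any fixed number of branches.

\begin{proposition}
The past $\cF$ of a maximal admissible family is block independent.
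\label{pr:indep}
\end{proposition}

The idea is that finitely many branches of length $rn$ predict $z\hat H$ along a further branch for a time longer than $rn$, while $\rho$ is predicted by its equivariance. By Proposition \ref{pr:rho} these two objects determine $y$.

\begin{proof}
All bounds and limits in this proof are in probability as $n\to\infty$, and we omit the rounding of times to integers. We use a consequence of Lusin's theorem:
\begin{enumerate}
\item[(L)] If $X_n$ and $\tilde X_n$ all have the same law on a separable metric space and ${\rm dist}(X_n,\tilde X_n)\to0$, then ${\rm dist}(\varphi(X_n),\varphi(\tilde X_n))\to0$ for every Borel map $\varphi$ to another such space.
\end{enumerate}

\myStep{1}{Set-up.}
Let $\alpha$ and $\beta_{\max}$ be the least and greatest weights on $\fu$, and put $\kappa=\alpha/(2\beta_{\max})$. Choose an ${\rm ad}\,\Lambda_0$-invariant complement $\mathfrak{v}$ of $\fh$ in $\fu$. Each element of $UP$ is uniquely $h\exp(\Phi)p$ with $h\in H$, $\Phi\in\mathfrak{v}$ and $p\in P$. This defines a rational map $\Phi$ on $G$, with components $\Phi_\beta$ of weight $\beta$. By Gaussian elimination there is a polynomial $\Delta$ on $G$, equal to $1$ on $U$, such that $\Delta\Phi$ is polynomial. Let $k\ge1$ be at least the dimension of the space $\mathcal{V}$ of functions on $H$ spanned by the coordinates of $h\mapsto(\Delta\Phi)(gh)$, for $g\in G$. The group $M_H$ acts polynomially on $\mathfrak{v}$ by $m\star\Phi(g)=\Phi(mg)$, and $\re^{\tau\Lambda_0}$ multiplies $\Phi_\beta$ by $\re^{\beta\tau}$.

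Fix $0<\ee<r$ and let $\tau=\tau_n$ be any sequence in $[\ee n,(1+\kappa)rn]$. Let $W=s_0\cdots s_{n-1}$, let $\omega^0=\omega$, and let $\omega^1,\ldots,\omega^k$ be branches at time $n$. Let $Y$ list the symbols of $\omega^1,\ldots,\omega^k$ on $[n,n+rn)$. Let $z_*$ be the representative of $y\circ T^n$ given by a fixed Borel section of $G\to G/H$. Let $\Theta$ record the entries of $z_*$ and $\re^{-n\Lambda_0}a^{(n)}$ to precision $\re^{-\ee n}$, with a single default value if some entry exceeds $\re^{\ee n}$ in modulus. Then $\Theta$ is $\cF_n$-measurable, $\sH(\Theta)=O(\ee n)$, and the probability of the default value tends to zero.

Let $\cD$ be generated by $\cF$, $\Theta$, $Y$, and the symbols of $\omega^0$ on $[n,n+\tau)$. Let $(\tilde\omega^0,\ldots,\tilde\omega^k)$ be a conditionally independent copy of $(\omega^0,\ldots,\omega^k)$ given $\cD$. Each $\omega^i$ and $\tilde\omega^i$ has law $\bP$, so their frames at any given time are bounded in $G$. Write $z_i$ and $\tilde z_i$ for the frames at time $n$.

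\myStep{2}{The copies separate only along $U$.}
The matrices $z_*^{-1}z_i$ and $\tilde z_*^{-1}\tilde z_i$ are bounded elements of $H$, and $z_*^{-1}\tilde z_*=1+O(\re^{-\ee n})$. Hence
\[
z_i^{-1}\tilde z_i=up,\qquad u\in U\text{ bounded},\qquad p\in P,\quad p=1+O(\re^{-\ee n}).
\]
The pair $\omega^i,\tilde\omega^i$ shares its next $\tau'$ symbols, where $\tau'=\tau$ if $i=0$ and $\tau'=rn$ otherwise. Let $a$ and $\tilde a$ be their cocycles \eqref{eq:a} over this stretch. Their frames at time $n+\tau'$ differ by right multiplication by the bounded element
\[
w=a\,z_i^{-1}\tilde z_i\,\tilde a^{-1}=(aua^{-1})(apa^{-1})(a\tilde a^{-1}).
\]
By \eqref{eq:sub}, $apa^{-1}=1+O(\re^{-\ee n/2})$ and $\|(a\tilde a^{-1})^{\pm1}\|\le\re^{o(n)}$. Thus $\|aua^{-1}\|\le\re^{o(n)}$, and so $w=(aua^{-1})(a\tilde a^{-1})+o(1)$. Taking block-diagonal parts shows that both factors are bounded in $G$. The two frames are therefore asymptotically equal in $G/UM_H$. By (L) and our normalisation of frames, they are asymptotically equal in $G/U$. Hence
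\begin{equation}
a\tilde a^{-1}\to1,\qquad w-aua^{-1}\to0,\qquad aua^{-1}\text{ is bounded}.
\label{eq:sep}
\end{equation}

\myStep{3}{Shearing.}
For $i\ge1$, equations \eqref{eq:sub} and \eqref{eq:sep} give $\|\Phi_\beta(z_i^{-1}\tilde z_i)\|\le\re^{-\beta rn+o(n)}$. Since $\Phi$ is left $H$-invariant, this is a bound on the function
\[
R_\beta(h)=\Phi_\beta(z_0^{-1}\tilde z_0h),\qquad h\in H,
\]
at the $k$ points $h=\tilde z_0^{-1}\tilde z_i$. By (A2), evaluation at these points is almost surely injective on $\mathcal{V}$, and their joint law does not depend on $n$. Also $\Delta(z_0^{-1}\tilde z_0h)\to1$ as a polynomial in $h$. So the derivative of $R_\beta$ at $h=1$ is at most $\re^{-\beta rn+o(n)}$.

Now take $i=0$ in Step 2 and put $\hat a=\re^{-\tau\Lambda_0}a$. With $R=\sum_\beta R_\beta$ we have
\[
\Phi(wh)=\hat a\star\re^{\tau\Lambda_0}\star R(\tilde a^{-1}h\tilde a).
\]
At $h=1$ the map $\hat a\star$ is evaluated at $\hat a^{-1}\star\Phi(w)$, which has size at most $\re^{o(n)}$, so its derivative there is at most $\re^{o(n)}$. Hence the derivative of $h\mapsto\Phi(wh)$ at $h=1$ is at most
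\[
\max_\beta\re^{\beta(\tau-rn)-\alpha\tau+o(n)}\le\re^{-\alpha\tau/2+o(n)}\to0.
\]
For $u'\in U$, the derivative of $h\mapsto\Phi(u'h)$ at $h=1$ vanishes exactly when $\Ad(u')\fh=\fh$. By \eqref{eq:sep} and compactness, ${\rm dist}(w,\hat H)\to0$.

\myStep{4}{Prediction.}
Compare $\omega^0$ and $\tilde\omega^0$ at time $n+\tau$. Their last $\tau$ symbols agree, and by Step 3 their cosets $z\hat H$ are asymptotically equal. They have the same value of $\rho$ at time $0$, so their values of $\rho$ at time $n+\tau$ differ by the action of
\[
(\tilde aa^{-1})\cdot a\big(\tilde a^{(n)}(a^{(n)})^{-1}\big)a^{-1}.
\]
This tends to $1$ by \eqref{eq:sub}, \eqref{eq:sep}, and the agreement of $\Theta$.

By Proposition \ref{pr:rho}, $\pi=\bP(s_0=R\mid\cF)$ is a Borel function of the past symbols, $z\hat H$ and $\rho$. By (L), the values of $\pi\circ T^{n+\tau}$ for the two copies differ by $o(1)$. So the conditional variance of $\pi\circ T^{n+\tau}$ given $\cD$ tends to zero. As the branches are conditionally independent, $\bP(s_{n+\tau}=R\mid\cD)=\bE(\pi\circ T^{n+\tau}\mid\cD)$. Therefore $\sH(s_{n+\tau}\mid\cD)\to h_\cF$. This is uniform in $\tau$ because the sequence $\tau_n$ was arbitrary.

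\myStep{5}{Iteration.}
Let $Y'$ list the symbols of $\omega^0$ on $[n,n+(1+\kappa)rn)$. Summing over $\tau$ gives
\[
\sH(Y'\mid\cF,\Theta,Y)\le(1+\kappa)rn\,h_\cF+\ee n+o(n),
\]
whereas conditioning also on $W$ gives exactly $(1+\kappa)rn\,h_\cF$. So $\sI(Y';W\mid\cF,\Theta,Y)\le\ee n+o(n)$.

Let $i(r)=\limsup_n\frac1n\sI(Y;W\mid\cF)$. Apply the last bound to $k$ fresh branches of length $(1+\kappa)rn$ and use the chain rule. This gives $i((1+\kappa)r)\le i(r)+O(\ee)$, where the error accounts for $\sH(\Theta)$ and $k\ee n$. Hence $i((1+\kappa)r)\le i(r)$ for all $r>0$. Since $i(r)\le kr\ln2\to0$ as $r\to0$, the function $i$ vanishes identically.
\end{proof}

\section{Varying the scale parameter}
\label{sec:scale}

Let $\eta(\omega)$ be the \emph{slow flag}, that is, the filtration of $\R^N$ by forward growth rates. Given a past $\cG$, let $Z$ be the Zariski closure of the conditional law of $\eta$. A \emph{relation} on an atom of $\cG$ is an almost sure identity
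\begin{equation}
\langle\alpha(\eta),x\rangle=\alpha_0(\eta),
\label{eq:rel}
\end{equation}
where $\alpha$ and $\alpha_0$ are rational functions on $Z$, and $\alpha\not\equiv0$ takes values in the covectors that annihilate $E^{cs}$.

\begin{proposition}
If $\cG$ is block independent and $h_\cG>0$, then almost no atom of $\cG$ has a relation.
\label{pr:norel}
\end{proposition}

\begin{proof}
Suppose a positive-measure set of atoms have a relation.

\myStep{1}{An analytic family of lines.}
Let $\pi^u$ be the projection onto $E^u$ along $E^{cs}$, let $\lambda_+$ be the least positive exponent, and put
\[
x(t)=-\sum_{j\ge1}t^{-j}\pi^uA_{s_0\cdots s_{j-1}}^{-1}b.
\]
This is holomorphic for $|t|>\re^{-\lambda_+}$, including $t=\infty$. Modulo $E^{cs}$ it is equivariant for $g_s(t)$, and $x(1)=\pi^ux$ because the orbit is bounded. Let $\eta^{cs}$ be a unit Pl\"ucker vector of $E^{cs}$, and represent $\eta$ by the tensor product of unit Pl\"ucker vectors of its subspaces. For an integer $e\ge1$ define
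\[
\xi(\omega;t)=\big((x(t),1)\wedge\eta^{cs}\big)\otimes\eta^{\otimes e}.
\]
This lies in a rational representation $\bV$ of $G$. The line it spans, also written $\xi$, is equivariant for $g_s(t)$. At $t=1$ it is the Oseledets space of the least exponent on $\bV$, and this exponent is simple. So there is $c>0$ for which the following hold with probability tending to one as $p\to\infty$.
\begin{enumerate}
\item[(F1)] If $\omega$ and $\omega'$ have law $\bP$ and share their symbols on $[0,p)$, then the lines $\xi(\omega;1)$ and $\xi(\omega';1)$ are within $\re^{-cp}$.
\item[(F2)] Fix $\ee>0$. If $|t-1|\le\re^{-\ee p}$ and a line $v$ is within $\re^{-\ee p}$ of $\xi(T^p\omega;1)$, then $g_{s_0\cdots s_{p-1}}(t)^{-1}v$ is within $\re^{-cp}$ of $\xi(\omega;t)$.
\end{enumerate}
For (F1), both lines are exponentially close to the least expanded singular direction of the same matrix. For (F2), use Lyapunov norms whose distortion up to time $p$ is much less than $\re^{\ee p/2}$. In these norms the projective maps $g_{s_j}(t)^{-1}$ uniformly contract small balls about the lines $\xi(T^{j+1}\omega;1)$, each into the next. The first ball contains both $v$ and $\xi(T^p\omega;t)$.

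Let $X(\omega)$ be the span of the conditional law of the line $\xi(\cdot\,;1)$. By Lemma \ref{le:zar} it is equivariant, of constant dimension $d$, and almost surely spanned by $d$ independent samples.

\myStep{2}{The dimension drops at $t=1$.}
For $d+1$ independent samples from an atom, let $\Delta(t)$ be the wedge product of their vectors $\xi(\cdot\,;t)$. Let $r(\omega)$ be the least order of vanishing of $\Delta$ at $t=1$ that occurs with positive probability. Conditioning on $s_0$ shows $r\circ T\ge r$, so $r$ is constant. We claim $r<\infty$ for a suitable $e$.

Any $\psi\in\bV^*$ satisfies $\psi(\xi(\omega;t))=\langle\alpha^\psi,x(t)\rangle-\alpha_0^\psi$, where $\alpha^\psi$ and $\alpha_0^\psi$ are polynomials in $(\eta^{cs},\eta)$ of bidegree $(1,e)$, and $\alpha^\psi$ annihilates $E^{cs}$. Given \eqref{eq:rel}, clear denominators and wedge the covector $(\alpha,-\alpha_0)$ with a constant form that does not vanish identically on $\eta^{cs}$. This produces $e$ and $\psi$ such that $\psi$ annihilates $X$ and $\alpha^\psi\not\equiv0$ on $Z$. Fix an $e$ that works on a positive-measure set of atoms.

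Suppose $r=\infty$. On such an atom, fix $d$ samples that span $X$ and for which $\Delta\equiv0$ for almost every further sample. By Cramer's rule there is $\psi(t)$ with $\psi(1)=\psi$, meromorphic on $|t|>\re^{-\lambda_+}$ including $\infty$, that annihilates these $d$ vectors. It therefore annihilates almost every $\xi(\omega;t)$. Expanding at $t=\infty$, we obtain the identity of formal series
\begin{equation}
\langle\alpha^{\psi(t)},\beta_{s_0s_1\cdots}(t)\rangle=-\alpha_0^{\psi(t)},
\label{eq:formal}
\end{equation}
where $\pi^u$ has been dropped because $\alpha^{\psi(t)}$ annihilates $E^{cs}$. Each coefficient of \eqref{eq:formal} involves finitely many symbols. Once these are fixed, it is a polynomial identity in the flag. By Lemma \ref{le:zar}, if it holds with positive probability then it holds on all of $Z$.

So we may evaluate at one fixed flag with $\alpha^\psi\ne0$. This shows that the series $\beta_w$ lie in one affine hyperplane over $\R((t^{-1}))$, as $w$ ranges over the words all of whose prefixes have positive conditional probability. Since $h_\cG>0$, along almost every future there are infinitely many times at which both symbols have positive probability. This contradicts Lemma \ref{le:formal}. Hence $r<\infty$.

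\myStep{3}{Constants.}
Let $D=(\dim\bV)^2$. Consider elements $\gamma_0,\ldots,\gamma_D$ of the form $g_{w'}(t)^{-1}g_w(t)$, acting on $\bV$, and the following semialgebraic conditions with parameters $R$, $\delta$, $\delta'$ and $v_*$.
\begin{enumerate}
\item[(P1)] There are real numbers $|c_i|\le R$ with $\|\gamma_0-\sum_{i\ge1}c_i\gamma_i\|\le\delta$.
\item[(P2)] There is a $d$-dimensional subspace $X'$ that contains a unit vector within $\delta'$ of $v_*$ and has ${\rm dist}(\gamma_iX',X')\le\delta$ for all $i\ge1$.
\end{enumerate}
Let $\sigma_0$ be given by (T2) for both, and fix an integer $J\ge2$ with
\begin{equation}
c(J-1)>2\sigma_0r.
\label{eq:J}
\end{equation}
The remaining steps use (T2) only on words about $J/2$ times shorter than the stretch over which (F2) contracts. This is the source of the contradiction.

\myStep{4}{Interchangeable blocks.}
For integers $q$ and $n$, take $d$ branches at time $n$. Let $\cD$ be generated by $\cG$ and the symbols on $[n,n+qn)$ of $\omega$ and these branches. For each $q$ there is $n=n_q\ge q$ with
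\begin{equation}
\sI(s_0\cdots s_{q-1};\cD\mid\cG)\le1/q.
\label{eq:start}
\end{equation}
Indeed, take a large multiple $n'$ of $q$, and expand $\sI(s_0\cdots s_{n'-1};\cD\mid\cG)=o(n')$ by the chain rule in steps of $q$. Some term in the first half is at most $1/q$, and we shift it to time $0$. From now on $q\to\infty$ and $n=n_q$.

Take $m$ conditionally independent copies of $\omega$ and its branches, given $\cD$. Each copy $\omega'$ of $\omega$ has law $\bP$, lies in the same atom of $\cG$, and shares the symbols of $\omega$ on $[n,n+qn)$. Let $W$ and $W'$ be their first $n$ symbols, and call $\gamma=g_{W'}^{-1}g_W$ a \emph{loop}. By (F1) for the branches, $X(T^n\omega)$ and $X(T^n\omega')$ are within $\re^{-cqn/2}$ with probability tending to one. These spaces are $g_WX(\omega)$ and $g_{W'}X(\omega)$. So with probability tending to one,
\begin{equation}
{\rm dist}(\gamma X(\omega),X(\omega))\le\re^{-cqn/3}.
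\label{eq:loop}
\end{equation}
By \eqref{eq:start} and Pinsker's inequality, the functions $\xi(\omega';\cdot)$ of the $m$ copies converge in joint law to those of $m$ independent samples from the atom. Fix $m$ and $C_0$ so large that, for large $q$, the following has probability greater than $1-\frac12J^{-D}$.
\begin{enumerate}
\item[(N)] For some $d+1$ copies, the functions $\xi(\omega';\cdot)$ are smaller than $C_0$ on a fixed disc about $t=1$, and the $r$th Taylor coefficient of their wedge product $\Delta$ is larger than $1/C_0$.
\end{enumerate}
Make this construction at $T^{jn}\omega$ for each of the blocks $[jn,(j+1)n)$ with $0\le j<J^D$. For each large $q$, select an outcome in which \eqref{eq:loop} and (N) hold in every block. We also require (F1) and (F2) for every copy at each of the boundedly many block boundaries where they are used below.

\myStep{5}{Stabilisation.}
Fix a non-principal ultrafilter on the values of $q$. Call a sequence \emph{negligible} if, for every $C$, it is at most $\re^{-Cn}$ in modulus on a member of the ultrafilter. The sequences of size $\re^{O(n)}$, modulo negligible ones, form a field $\mathbb{F}$. We move loops from one block boundary to another by conjugating with the symbols of $\omega$. The results are again of the form $g_{w'}^{-1}g_w$, and are matrices over $\mathbb{F}$.

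To each interval of blocks associate the $\mathbb{F}$-span in ${\rm End}(\bV\otimes\mathbb{F})$ of its loops, moved to a common time. Its dimension lies between $1$ and $D$. Divide the $J^D$ blocks into $J$ equal intervals. If one of them has a smaller span than the whole, pass to it and repeat. After fewer than $D$ repetitions we reach consecutive intervals $I_1,\ldots,I_J$, each of $k\ge1$ blocks, with the same span. Reset time to zero at the start of $I_1$, so that $I_J$ starts at $p=(J-1)kn$. For each $I_i$ choose a spanning list of $D$ of its loops.

\myStep{6}{Persistence.}
At $t=1$, each loop in the list of $I_i$ satisfies (P1) with respect to the list of $I_{i+1}$, when all are moved to the start of $I_i$. Each loop of the first block satisfies (P1) with respect to the list of $I_1$. Here $R=\re^{O(n)}$ and $\delta$ is negligible. By \eqref{eq:loop}, the list of $I_J$, moved to time $p$, satisfies (P2) with $X'=X(T^p\omega)$, with $\delta$ negligible, $\delta'=2^{-\lfloor n/2\rfloor}$, and $v_*$ a dyadic approximation of a unit vector in $\xi(T^p\omega;1)$.

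All words involved have length at most $2kn$, and all parameters can be taken in $\Xi_{2kn}$. By (T2), these statements remain true at any real $t_n$ with $|t_n-1|\le\re^{-2\sigma_0kn}$. Let $X'$ and the line $v\subset X'$ be given by (P2) at $t_n$, and put $X'_0=g_{s_0\cdots s_{p-1}}(t_n)^{-1}X'$. Over $\mathbb{F}$, and with all loops moved to time $0$, the list of $I_J$ preserves $X'_0$. By the chain of relations (P1), so do all the lists, and so does every loop $\gamma(t_n)$ of the first block.

Let $\omega'$ be one of the $d+1$ copies given by (N) for the first block, with loop $\gamma$, and let $w'$ be its first $p$ symbols. Then
\[
g_{w'}(t_n)^{-1}v=\gamma(t_n)\,g_{s_0\cdots s_{p-1}}(t_n)^{-1}v
\]
is at a negligible distance from $X'_0$. By (F1), $v$ is within $O(2^{-n/2})$ of $\xi(T^p\omega';1)$. So by (F2) the line $\xi(\omega';t_n)$ is within $2\re^{-cp}$ of $X'_0$. As $\dim X'_0=d$,
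\[
\|\Delta(t_n)\|=O\big(\re^{-c(J-1)kn}\big).
\]
On the other hand, by (N) and Taylor's theorem we can choose $t_n$ in the permitted interval so that $\|\Delta(t_n)\|$ is at least a positive constant times $\re^{-2\sigma_0rkn}$. This contradicts \eqref{eq:J}.
\end{proof}

We also need the above in reversed time. The sequence $\check x_n=x_{-n}-b$ satisfies $\check x_{n+1}=A_{s_{-n-1}}^{-1}\check x_n-b$, which has the same form with the matrices inverted. Its scaled maps are conjugate to $g_s(1/t)^{-1}$ by translation by $b$, and $b$ can be read from $g_L(t)$, so (T2) holds for them. Lemma \ref{le:formal} covers the inverted matrices. The proofs of Lemmas \ref{le:zar} and \ref{le:slow} and Proposition \ref{pr:norel} do not use the rule by which a point determines its symbol. Hence these three results hold in reversed time.

\section{Proofs of the main theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:rigid}]
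Take a maximal admissible family on the lift of the segment measure. Its past $\cF$ is block independent by Proposition \ref{pr:indep}. Also $h_\cF>0$, since otherwise $x$ would be $\cF$-measurable, contrary to (A1).

Let $\R^N=E^u_0\oplus E^{cs}_0$ be the splitting defined by $\Lambda_0$. Let $V\subset E^u_0$ be the space of translations in $H$, and let $H_{\rm lin}$ be the group of linear parts of $H$. Then $H_{\rm lin}$ preserves $V$, and there is a polynomial section $\varsigma:H_{\rm lin}\to H$. Suppose $V\ne E^u_0$, and choose a nonzero covector $\alpha_*$ that annihilates $V\oplus E^{cs}_0$.

On an atom of $\cF$ the frames are $z=z_*h$, with $z_*$ fixed and $h\in H$. The linear part $l$ of $h$ is a rational function of the slow flag, because a block upper unitriangular matrix is a rational function of its image of the opposite flag. Since $z_*^{-1}x=h\cdot0\in\varsigma(l)\cdot0+V$, we have
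\[
\big\langle\alpha_*,\,l^{-1}\big(z_*^{-1}x-\varsigma(l)\cdot0\big)\big\rangle=0.
\]
This is a relation, which contradicts Proposition \ref{pr:norel}. So $V=E^u_0$ and $D=x+E^u$. By (A1), the law of $x$ given $\cF$ is absolutely continuous on $x+E^u$. The same is then true for the coarser conditioning of Definition \ref{df:srb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The last assertion is Lemma \ref{le:ae}.

\myStep{1}{Parts (a) and (b).}
The value $\lambda(x)$ is attained along a subsequence by some basis vector $v=e_i$. A limiting distribution $\mu$ along this subsequence has $\int\chi\,d\mu=\lambda(x)$. By Proposition \ref{pr:seg}, $\int\chi\,d\mu_1\ge\lambda(x)$. So $\mu_1$ gives positive weight to components with $\chi\ge\lambda(x)$, and by Theorem \ref{th:rigid} these project to SRB measures. Under \eqref{eq:unif} we have $\chi\ge\chi_0$ almost everywhere for every $\mu$. Hence $\mu_0=0$, and (b) follows in the same way.

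\myStep{2}{The entropy formula.}
Let $\nu$ be an ergodic SRB measure and let $\cG$ be the past in Definition \ref{df:srb}. Let $\varphi$ be the logarithm of the volume of $K\cap(x+E^u)$. By Lemma \ref{le:unif}, the conditional information of $s_0$ equals $\ln|\det(A_{s_0}|_{E^u})|+\varphi-\varphi\circ T$. The coboundary is integrable, so has mean zero. Thus $h_\cG$ is the sum of the positive exponents. The entropy of $\nu$ is at least that of its symbol process, which is at least $h_\cG$. The reverse bound is Ruelle's inequality \cite{Ru78}, whose proof applies because $f$ is Lipschitz and each iterate is affine near $\nu$-almost every point.

\myStep{3}{Stable discs.}
Suppose $\nu$ has no zero exponent. If $E^s=\{0\}$ then $\nu$ is absolutely continuous, hence physical, so assume $E^s\ne\{0\}$. The symbols $(s_n)_{n\ge0}$ determine $x+E^s$, so they generate a past for the reversed system. Its entropy is the entropy $h>0$ of the symbol process. It is block independent, because the left side of \eqref{eq:indep} is at most $\sH(s_1\cdots s_{Cn})-Cnh=o(n)$.

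Suppose the conditional law of $x$ were carried by a hyperplane of $x+E^s$. Composing the equation of the hyperplane with the projection onto $E^s$ along $E^u$ would give a relation for the reversed system. By Proposition \ref{pr:norel} the law therefore spans $x+E^s$. By Lemma \ref{le:slow} in reversed time, almost every $x$ is the centre of a disc in $x+E^s$ whose points share its forward itinerary and remain in $B$.

\myStep{4}{The basin has positive volume.}
There are $\delta>0$, an unstable plane $D$, and a compact set $\Gamma\subset D$ with $\vol_D(\Gamma)>0$, with these properties. The points of $\Gamma$ are Oseledets regular, lie in the basin of $\nu$, and have orbits that miss $\Sigma$. Their stable discs have radius at least $\delta$ and make an angle of at least $\delta$ with $D$.

For each word $w$ of length $n$ followed by a point of $\Gamma$, let $C_w$ be the convex set of points that follow $w$ while remaining in $B$. It contains the convex set $C_w\cap D$ and a stable disc through one of its points. So $\vol(C_w)\ge c\,\vol_D(C_w\cap\Gamma)$, where $c>0$ depends only on $\delta$ and $N$. Distinct $C_w$ overlap in null sets, so their union has volume at least $c\,\vol_D(\Gamma)$. These unions decrease with $n$, and their intersection has positive volume. By compactness, almost every $x'$ in the intersection shares its whole itinerary with some $x\in\Gamma$. Both orbits are bounded, so $x'-x\in E^s$ and $x'$ lies in the basin of $\nu$.
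\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bcnf}]
Every map \eqref{eq:f} close to an instance of the BCNF is affinely conjugate to the instance that has the same two characteristic polynomials and the same sign in $b=\pm e_1$ \cite{Di03,Si16}. The resulting map $(A_L,\zeta,b)\mapsto\theta$ is the identity on normal forms, so it is a submersion near them. Properties (a)--(c) are invariant under this conjugacy. By Theorem \ref{th:main}, the set of $\theta$ at which they fail has a null preimage, and is therefore null.
\end{proof}

\section{Discussion}
\label{sec:conc}

For almost all parameter values, one positive exponent on a set of positive volume gives an SRB measure, whatever the dimension. So in any region of parameter space where a trapping region and an invariant expanding cone have been constructed, by hand or by computer, SRB measures exist almost everywhere with no further verification.

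Our results have three limitations. First, we have not shown that zero exponents are absent for almost all parameter values, and an SRB measure with a zero exponent is not known to be physical. Second, we have not shown that almost every point with a positive exponent has only one limiting distribution, or that there are only finitely many ergodic SRB measures. Third, (T1) excludes rational parameter values, so the theorems concern regions of parameter space and not individual numerical examples. The example in \S\ref{sec:bcnf} shows that Theorem \ref{th:rigid} does require some parameter values to be excluded.

The algebraic form of \eqref{eq:f} enters mainly through Lemmas \ref{le:hits} and \ref{le:formal}. It would be of interest to prove their analogues for maps with several switching manifolds.

\end{document}
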